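\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\wt}{wt}

\title{Maximal operators of Mandelbrot cascades on curves}
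\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the maximal operator generated by the dilates of a Mandelbrot cascade on a smooth nondegenerate curve in $\R^d$, $d\ge2$. We prove that its critical Lebesgue exponent is almost surely $d/\alpha_{\min}$, where $\alpha_{\min}$ is the infimum of the lower pointwise dimension. In the plane, this is a sharp version of Bourgain's circular maximal theorem for multifractal measures of arbitrarily small dimension.
\end{abstract}

\maketitle

\section{Introduction}

The maximal operator of a finite measure $\mu$ on $\R^d$ is
\[
M_\mu f(x)=\sup_{t>0}\int|f(x+ty)|\,d\mu(y)\,.
\]

Bounding $M_\mu$ for singular $\mu$ is one of the classical uses of Fourier decay. Stein \cite{Stein} treated spheres in dimension at least three, and Rubio de Francia \cite{RdF} showed that $M_\mu$ is bounded on some $L^p$, $p<\infty$, whenever $\mu$ has compact support and Fourier dimension larger than $1$. Measures on curves never meet this condition. For arc length on the circle, boundedness for $p>2$ is a theorem of Bourgain \cite{Bourgain}. For arc length on a nondegenerate curve in $\R^d$, the sharp range $p>d$ was obtained for $d=3$ by Ko, Lee and Oh \cite{KLO} and by Beltran, Guo, Hickman and Seeger \cite{BGHS}, and for $d=4$ by Gan, Maldague and Oh \cite{GMO}, who also give a smaller range for $d\ge5$.

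Less is known for fractal measures. On the line, {\L}aba and Pramanik \cite{LP} constructed Cantor measures of any dimension above $2/3$ with a bounded maximal operator. Shmerkin and Suomala \cite{SS} lowered the threshold to $1/2$ and found the sharp exponent for a sequence of dimensions. For small dimensions, {\L}aba \cite{Laba} proved estimates with a loss of derivatives.

The Fourier dimension of Mandelbrot cascades was computed in \cite{CHQW,CLS}. Ryou and Suomala \cite{RS} then showed that on a planar curve with nonvanishing curvature it equals
\[
\alpha_{\min}=\inf\{\dim(\mu,x)\,:\,x\in\spt\mu\}\,,
\]
where $\dim(\mu,x)$ is the lower pointwise dimension. The moment assumptions were relaxed in \cite{CFQ}. These results invite the question whether the circular maximal theorem survives when arc length is replaced by a cascade. We answer it, with the sharp exponent, in all dimensions.

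Let $d\ge2$, and let $\gamma\colon[0,1]\to\R^d$ be a $C^\infty$ curve with $\det(\gamma',\dots,\gamma^{(d)})\ne0$. Let $\mu$ be a Mandelbrot cascade on $\gamma$, under the assumptions of \cite{RS} on the weights; these are recalled in Section~\ref{sec:model}.

\begin{theorem}\label{thm:main}
Almost surely on non-extinction, $M_\mu$ is bounded on $L^p(\R^d)$ for all $p>d/\alpha_{\min}$ and unbounded for all $p<d/\alpha_{\min}$.
\end{theorem}

For $d=2$, the critical exponent is therefore $2/\dim_F\mu$, by \cite{RS}. For fractal percolation of dimension $s\in(0,1)$ on the curve, it is $d/s$. For the lognormal weights $e^{\sigma N-\sigma^2/2}$ in base $b$, it is $d(1-\sigma/\sqrt{2\ln b})^{-2}$. Constant weights are allowed and give the range $p>d$ for arc length; we do not use the maximal theorems quoted above. We do not decide the endpoint $p=d/\alpha_{\min}$, and we require more smoothness of $\gamma$ than \cite{RS}.

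The usual density argument, and an application to indicator functions, give the following.

\begin{corollary}
Almost surely on non-extinction, the following hold.
\begin{enumerate}
\item If $f\in L^p_{\rm loc}$ and $p>d/\alpha_{\min}$, then $\int f(x+ty)\,d\mu(y)\to\mu(\R^d)f(x)$ as $t\to0$, for almost every $x$.
\item If a Borel set contains a set $x+t_x\spt\mu$, $t_x>0$, for every $x$ in a set of positive Lebesgue measure, then it has positive Lebesgue measure.
\end{enumerate}
\end{corollary}

The proof has a deterministic and a probabilistic part. The deterministic part bounds tangencies between dilates of the curve, with a loss only at those scales where the relevant subsets of the curves do not branch. It rests on a commutator argument modelled on the high entropy method of Einsiedler and Katok \cite{EK}, combined with entropy sums over scales in the spirit of \cite{HS}. The closest results known to us are the lossless Furstenberg and projection estimates for spread-out families of flats, due to Orponen and Shmerkin \cite{OS} and to Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}; our proof does not use them. The probabilistic part shows that a function on a small window can correlate with only a few of the many independent pieces of the cascade that may be moved into that window.

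Section~\ref{sec:prel} sets up the model and proves the moment and concentration bounds. The incidence estimate is in Section~\ref{sec:inc}, and Section~\ref{sec:vec} turns it into a vector-valued maximal inequality. We prove boundedness in Section~\ref{sec:upper} and unboundedness in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation for cascades and curves}\label{sec:model}
Fix an integer $b\ge2$. Let $\Q_n$ be the half-open $b$-adic subintervals of $[0,1)$ of length $b^{-n}$, and write $y_I$ for the left endpoint of $I$. Let $W=(W_i)_{0\le i<b}$ be a non-negative random vector with finite moments of all orders, such that
\[
\E W_i=1\,,\qquad\sum_i\E(W_i\log_bW_i)<b\,.
\]
Attach an independent copy of $W$ to each $b$-adic interval. Put $\nu_0=1$, and obtain $\nu_{n+1}$ by multiplying $\nu_n$, on the $i$th child of each $I\in\Q_n$, by the $i$th weight attached to $I$. We identify densities with measures. Let $\nu$ be the weak limit of $\nu_n$, and let $\mu=\nu\circ\gamma^{-1}$. Put
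\[
\tau(q)=q-\log_b\sum_i\E W_i^q\,.
\]
We use two known facts.
\begin{itemize}
\item[(F1)] If $q>1$ and $\tau(q)>0$, then $\sup_n\E\,\nu_n([0,1])^q<\infty$; see \cite{KP,Liu}.
\item[(F2)] Almost surely on non-extinction, the infimum of $\dim(\nu,y)$ over $\spt\nu$ equals $\alpha_{\min}=\sup_{q>1}\tau(q)/q\in(0,1]$; see \cite{Molchan,Barral} and \cite[Section 2.1]{RS}.
\end{itemize}
Until Section~\ref{sec:lower}, we fix $d/\alpha_{\min}<p<\infty$ and $q>1$ such that
\[
\alpha:=\tau(q)/q>d/p\,.
\]
In particular $\alpha<1$, $p>2$ and $\alpha/2>1/p$. For random variables, $\|\cdot\|_q$ is the norm of $L^q(\PP)$. Implicit constants may depend on $\gamma,W,p,q$. We write $D=d(d+1)/2$.

The induction requires a slightly larger class of measures. Let $Z\ge0$ satisfy $\E Z=1$ and $\|Z\|_q\le2$. We define $\nu_n^Z$ by multiplying $\nu_n$ on each $I\in\Q_n$ by a new independent copy of $Z$. We call $\nu_n^Z$ \emph{admissible of depth $n$}, and $\nu$ admissible of depth $\infty$. The total mass of an admissible measure is bounded in $L^q(\PP)$, by (F1) and Minkowski's inequality. If $\rho$ is admissible of depth at least $m$, then its restriction to $I\in\Q_m$ is $\nu_m(I)$ times a rescaled copy of an admissible measure $\rho_I$. The $\rho_I$ are i.i.d.\ and independent of $\nu_m$.

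Let $\gamma_\circ(s)=(s,s^2,\dots,s^d)$. For an interval $I$, let $A_I$ be the matrix with columns $|I|^k\gamma^{(k)}(y_I)/k!$, $1\le k\le d$, and put
\[
\gamma_I(s)=A_I^{-1}\big(\gamma(y_I+|I|s)-\gamma(y_I)\big)\,.
\]
Then $|\det A_I|\sim|I|^D$, and Taylor's formula gives $\gamma_I=\gamma_\circ+O(|I|)$ in every $C^k[0,1]$. If $I'\subset I$, $|I'|=\delta|I|$ and $y_{I'}=y_I+s|I|$, then
\begin{equation}\label{eq:frames}
A_I^{-1}A_{I'}\ \text{ has columns }\ \delta^k\gamma_I^{(k)}(s)/k!\,.
\end{equation}
The matrices with columns $\gamma_I^{(k)}(s)/k!$, and their inverses, are uniformly bounded.

\subsection{Auxiliary results for the cascades}
Let $\cN\subset\{1,\dots,n\}$. A set $S\subset\Q_n$ is \emph{$\cN$-thin} if, for each $l\in\cN$, every interval of $\Q_{l-1}$ has at most one child that contains an element of $S$. For weights $a\colon\Q_n\to[0,\infty)$, put
\[
a_\cN=\max\Big\{\sum_{I\in S}a(I)\,:\,S\text{ is $\cN$-thin}\Big\}\,.
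\]
A \emph{$w$-block} is a set of levels $\{lw+1,\dots,(l+1)w\}$. The next lemma is an iterated form of the mixed norm estimates in \cite[Section 2.2]{RS}.

\begin{lemma}\label{lem:mixed}
Let $a(I)=\nu_n(I)H_I$, where the $H_I\ge0$ are independent copies of $H$, independent of $\nu_n$. Suppose that $w$ divides $n$ and that $\cN$ is a union of $w$-blocks. Then
\[
\|\max a\|_q\le b^{-\alpha n}\|H\|_q\,,\qquad\|a_\cN\|_q\le C_0^{n/w}b^{-\alpha|\cN|}\|H\|_q\,,
\]
with $C_0$ independent of $w$.
\end{lemma}

\begin{proof}
The first bound follows from $\E\sum_I\nu_n(I)^q=b^{-\alpha qn}$. For the second, split off the first block. Then $a_\cN$ equals $\max_{I\in\Q_w}\nu_w(I)X_I$ if this block lies in $\cN$, and $\sum_{I\in\Q_w}\nu_w(I)X_I$ otherwise. Here the $X_I$ are independent copies of the corresponding quantity for the remaining blocks, independent of $\nu_w$. In the first case the $L^q$ norm is at most $b^{-\alpha w}\|X_I\|_q$. In the second it is at most $C_0\|X_I\|_q$, by Minkowski's inequality conditional on $\nu_w$ and (F1). Now iterate.
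\end{proof}

\subsection{A concentration inequality}
We start with a standard symmetrization argument.

\begin{lemma}\label{lem:sym}
Let $X_1,\dots,X_N$ be independent real random variables with mean zero, and let $V=(\sum X_i^2)^{1/2}$. For $\lambda\ge1$,
\[
\PP\Big(\Big|\sum X_i\Big|>\lambda V+12\lambda\E V\Big)\le4e^{-\lambda^2/2}\,.
\]
\end{lemma}

\begin{proof}
Take an independent copy $(X_i')$, with square function $V'$. By symmetrization, $\E|\sum X_i'|\le2\E V$. So with probability at least $1/2$, we have $|\sum X_i'|\le8\E V$ and $V'\le4\E V$. Together with the event in the statement, this forces $|\sum(X_i-X_i')|>\lambda(\sum(X_i-X_i')^2)^{1/2}$. By symmetry and Hoeffding's inequality, the latter has probability at most $2e^{-\lambda^2/2}$.
\end{proof}

Let $E_l\varphi$ be the function obtained by averaging $\varphi$ over each interval of $\Q_l$. Given $K\ge2$, put
\[
\|\varphi\|_*=\sup_{l\ge0}\ \max\{1,(Kb^{-l})^{1/p'}\}\,\|E_l\varphi\|_{L^p[0,1]}\,.
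\]
This norm is comparable to the $L^p$ norm for functions oscillating at frequency $K$. Note that $\|\varphi\|_*\le K\|\varphi\|_\infty$.

\begin{lemma}\label{lem:test}
Let $\rho$ be admissible, $K\ge2$ and $\lambda\ge1$. There is a function $Z^*\ge0$ of the weights defining $\rho$ such that
\[
\|Z^*\|_q\lesssim\lambda^2(\log K)^3K^{-\alpha/2}
\]
and, for every fixed continuous $\varphi$,
\[
\PP\Big(\Big|\int\varphi\,d\rho\Big|>Z^*\|\varphi\|_*\Big)\lesssim e^{-\lambda^2/2}\,.
\]
\end{lemma}

\begin{proof}
We may take $\varphi$ real. Let $h_l=\nu_l$ up to the depth of $\rho$, and $h_l=\rho$ afterwards, with natural filtration $\F_l$. Each $h_l$ is constant on the intervals of $\Q_l$. Given $\F_l$, the restrictions of $h_{l+1}-h_l$ to these intervals are independent and centred. Put
\[
M_l=\max_{I\in\Q_l}\int_Ih_l\,,\quad N_l=M_l+M_{l+1}+\E(M_{l+1}|\F_l)\,,\quad Y=1+\sum_{i\ge0}b^{i/p}N_i^{1/2}\,.
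\]
Then $\|N_l\|_q\lesssim b^{-\alpha l}$, and so $\|Y\|_{2q}\lesssim1$.

Apply Lemma~\ref{lem:sym}, conditionally on $\F_i$, to $X_I=\int_I\psi(h_{i+1}-h_i)$, $I\in\Q_i$. For $h\in\{h_i,h_{i+1}\}$ we have $(\int_I\psi h)^2\lesssim(M_i+M_{i+1})\int_I\psi^2h$. Using Cauchy--Schwarz for $\E(V|\F_i)$, we get, outside probability $4e^{-\lambda^2/2}$,
\begin{equation}\label{eq:conc1}
\Big|\int\psi(h_{i+1}-h_i)\Big|\lesssim\lambda N_i^{1/2}\Big(\int\psi^2(h_i+h_{i+1})\Big)^{1/2}\,.
\end{equation}
If $\psi\ge0$ and $\|\psi\|_{p/2}\le1$, then instead $\int_I\psi h\lesssim b^{2i/p}(M_i+M_{i+1})$. With $S_i=\int\psi h_i$, this gives, outside the same probability,
\begin{equation}\label{eq:conc2}
|S_{i+1}-S_i|\lesssim\lambda b^{i/p}N_i^{1/2}(S_i+S_{i+1})^{1/2}\,,
\end{equation}
and hence $|S_{i+1}^{1/2}-S_i^{1/2}|\lesssim\lambda b^{i/p}N_i^{1/2}$.

Fix $l$, put $\varphi_l=E_{l+1}\varphi$, and replace $\lambda$ by $\lambda_l=(l+1)\lambda$. By \eqref{eq:conc2} for $\psi=\varphi_l^2/\|\varphi_l\|_p^2$ and $i\le l$, we have $(\int\varphi_l^2h_i)^{1/2}\lesssim\lambda_lY\|\varphi_l\|_p$ for all $i\le l+1$. Then \eqref{eq:conc1} gives
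\[
\Big|\int\varphi(h_{l+1}-h_l)\Big|\lesssim\lambda_l^2N_l^{1/2}Y\|\varphi_l\|_p\,.
\]
The exceptional probabilities, summed over $l$, are $O(e^{-\lambda^2/2})$. So we may take
\[
Z^*=CK^{-1/p'}+C\lambda^2Y\sum_{l\ge0}(l+1)^2N_l^{1/2}\min\{1,(b^l/K)^{1/p'}\}\,.
\]
The moment bound follows from H\"older's inequality and $1/p'>\alpha/2$.
\end{proof}

\section{An incidence estimate for the moment curve}\label{sec:inc}

For $g=(g_0,\dots,g_d)\in\R^{d+1}$, define
\[
(U_yg)_k=\sum_{l\le k}\binom kl(-y)^{k-l}g_l\,,\qquad(\Delta_\delta g)_k=\delta^{-k}g_k\,.
\]
Then $U_yU_{y'}=U_{y+y'}$, $\Delta_\delta U_{\delta y}=U_y\Delta_\delta$ and $U_y(1,\gamma_\circ(y))=(1,0)$. We think of $g=(-t,x)$ as the curve $x+t\gamma_\circ$. The integer part $\lfloor\Delta_\delta U_yg\rfloor$, taken coordinatewise, records the $\delta\times\delta^2\times\dots\times\delta^d$ box that this curve follows near the parameter $y$.

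Let $B$ be an integer and $\delta=B^{-L}$. We identify $\delta\Z\cap[0,1)$ with the $B$-adic intervals of length $\delta$, and understand thinness in base $B$. A finite set $\cL\subset\delta^d\Z^{d+1}$ is \emph{sparse} if each $B$-adic cube of side $B^{-di}$, $0\le i\le L$, contains at most $B^{d^2(L-i)}$ of its points. Put $\pi(g,y)=(y,\lfloor\Delta_\delta U_yg\rfloor)$.

\begin{theorem}\label{thm:inc}
Let $\eps>0$, $B\ge B_0(\eps)$ and $L\ge L_0(B,\eps)$. Let $\cL$ be sparse and let $\cI\subset\cL\times(\delta\Z\cap[0,1))$ be nonempty. Then there are $\cN\subset\{1,\dots,L\}$ and $\cI'\subset\cI$ such that $|\cI'|\ge\delta^\eps|\cI|$, every fibre $\{y:(g,y)\in\cI'\}$ is $\cN$-thin, and
\[
\delta^{d^2}|\cI|\le\delta^{-\eps}B^{D|\cN|}\,\delta^D|\pi(\cI)|\,.
\]
\end{theorem}

In this section, logarithms, entropy $H$ and mutual information $I$ are in base $B$. We write $[u]_j=B^{-j}\lfloor B^ju\rfloor$, and $\kappa$ denotes any quantity $C_d/\ln B$. Let
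\[
\fg(X|X')=\E\max_x\PP(X=x\,|\,X')
\]
be the probability of guessing $X$ from $X'$. By Jensen's inequality, $H(X|X')\ge-\log\fg(X|X')$. If $X''$ takes at most $N$ values for each value of $X'$, then $\fg(X|X'')\le N\fg(X|X')$.

The following lemma is the commutator argument. Put $a=10d^2$.

\begin{lemma}\label{lem:comm}
Let $B$ be large. Let $t,y\in[0,1)$ and $\zeta\in\R^d$ be finitely valued random variables. Suppose that:
\begin{enumerate}
\item each value of $[t]_d$, and each value of $[y]_1$, has probability at most $1/(6d)$;
\item there are finitely valued $\tilde\zeta,\tilde z$, within $O(B^{-a})$ of $\zeta$ and $\zeta-t\gamma_\circ(y)$ respectively, such that $I(y;t,\tilde\zeta)$ and $I(t;y,\tilde z)$ are at most $B^{-2a-1}$.
\end{enumerate}
Then $H\big(\lfloor\zeta\rfloor\,\big|\,(\lfloor\zeta_k/B^k\rfloor)_{k=1}^d\big)\ge D-\kappa$.
\end{lemma}

\begin{proof}
Let $t'$ be a copy of $t$ and let $y_1,\dots,y_d$ be copies of $y$, all independent of each other and of the given variables. Put $\omega=(\zeta,t,t',y,y_1,\dots,y_d)$. A \emph{test function} is a function of $\omega$ that is bounded by $1$ and $1$-Lipschitz in $\zeta$.

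Let $\sigma_k$ interchange $y$ and $y_k$. Let $\sigma$ interchange $t$ and $t'$ and replace $\zeta$ by $\zeta+(t'-t)\gamma_\circ(y)$, so that it preserves $\zeta-t\gamma_\circ(y)$. Composition with these maps preserves the class of test functions. By (2) and Pinsker's inequality, the law of $(y,(t,\tilde\zeta))$ is within $B^{-a}$ in total variation of the product of its two marginals, and the same holds for $(t,(y,\tilde z))$. Under the product laws, the interchanges preserve the distribution. Hence composition with $\sigma$ or $\sigma_k$ changes the expectation of a test function by $O(B^{-a})$.

Applying $\sigma,\sigma_k,\sigma,\sigma_k$ in turn restores all variables except $\zeta$, which is translated by
\[
s_k=(t'-t)(\gamma_\circ(y)-\gamma_\circ(y_k))\,.
\]
Let $N=B^{3d^2}$. For $0\le n_k<N$, translating $\zeta$ by $\sum n_ks_k$ therefore changes the expectation of a test function by $O(NB^{-a})=O(B^{-D})$.

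Let $\Omega$ be the event that $|t-t'|\ge B^{-d}$ and that $y,y_1,\dots,y_d$ are $B^{-1}$-separated. By (1), its probability given $(\zeta,t,y)$ is at least $2^{-d-1}$. On $\Omega$, Vandermonde's formula gives $|\det(s_1,\dots,s_d)|\ge B^{-d^2-D}$, while $|s_k|\lesssim1$.

In each box of the grid with sides $B,B^2,\dots,B^d$, choose a unit grid cube most likely to contain $\zeta$. Let $S$ be the union of these cubes and $\psi=(1-\operatorname{dist}(\cdot,S))_+$. We claim that on $\Omega$, for all $u\in\R^d$,
\begin{equation}\label{eq:avg}
N^{-d}\sum_{0\le n_k<N}\psi\Big(u+\sum n_ks_k\Big)\lesssim B^{-D}\,.
\end{equation}
Indeed, the parallelepiped $P=u+\sum[0,N)s_k$ is tiled by $N^d$ translates of $\sum[0,1)s_k$, which have diameter $O(1)$. The tiles contributing to \eqref{eq:avg} lie within $O(1)$ of $S$. Their total volume is thus $O(B^{-D})$ times that of the $CB^d$-neighbourhood of $P$. By the determinant bound and the choice of $N$, this neighbourhood lies in the concentric dilate $3P$. This proves \eqref{eq:avg}.

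Using the test function $\psi(\zeta)\mathbf 1_\Omega$ and averaging over $(n_k)$, we get $\PP(\zeta\in S)\lesssim\E\,\psi(\zeta)\mathbf 1_\Omega\lesssim B^{-D}$. The left side is the relevant guessing probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inc}]
It suffices to prove the statement with $\eps$ replaced by $C_d\eps$.

\emph{Step 1: refinement.} For $0\le i\le L$, let
\[
\cH_i(g,y)=\Big(y,\ \big([(U_yg)_k]_{kL+(d-k)i}\big)_{k=0}^d\Big)\,.
\]
These partitions increase with $i$, and $\cH_0$ is equivalent to $\pi$. Consider the triples $\cI'\subset\cI$, $\cN\subset\{1,\dots,L\}$, $\cK\subset\{0,\dots,L-1\}$ such that, on $\cI'$,
\begin{itemize}
\item $[y]_j$ is a function of $(g,[y]_{j-1})$ for $j\in\cN$;
\item $[g_0]_{d(i+1)}$ is a function of $\cH_i$ for $i\in\cK$.
\end{itemize}
Choose one that maximizes $|\cI'|\eps^{-|\cN|-|\cK|}$. Then $|\cI'|\ge\eps^{2L}|\cI|\ge\delta^\eps|\cI|$ if $B$ is large.

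Let $(G,Y)$ be uniform on $\cI'$, and write $Y_j=[Y]_j$. The two properties above pass to subsets of $\cI'$. Since we could keep only the pairs on which the best guess is correct, maximality gives
\begin{equation}\label{eq:spread}
\fg(Y_j|G,Y_{j-1})\le\eps\quad(j\notin\cN)\,,\qquad\fg([G_0]_{d(i+1)}|\cH_i)\le\eps\quad(i\notin\cK)\,.
\end{equation}
Passing from $\cH_i$ to $\cH_{i+1}$ reveals $d$ digits of $G_0$ and $d^2-D$ other digits. Hence
\begin{equation}\label{eq:upperH}
H(\cH_i)\le\log|\pi(\cI)|+(d^2-D)i+d\,\#\{i'<i:i'\notin\cK\}\,.
\end{equation}
We will find an $i$, preceded by at most $\eps L$ indices outside $\cK$, such that
\begin{equation}\label{eq:lowerH}
H(\cH_i)\ge\log|\cI'|-(d^2-D)(L-i)-D|\cN|-C_d\eps L\,.
\end{equation}
These two inequalities prove the theorem. If at most $\eps L$ indices lie outside $\cK$, then $i=L$ works, since $\cH_L$ determines $(G,Y)$ up to $O(1)$ choices. We assume from now on that there are more.

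\emph{Step 2: approximate independence.} Put $M=2a+2$ and $K=M+a$. Let $V$ be uniform on $\{0\}\times[0,B^M)^d$ and independent of $(G,Y)$. All entropies and guessing probabilities below are also conditional on $V$. For $i,j\ge0$, let
\[
\zeta=\zeta^{i,j}=B^{di}\Delta_{B^{-j}}U_{Y_j}(G+V)\,,\qquad\zeta'=(\zeta_1,\dots,\zeta_d)\,.
\]
Each coordinate of $\zeta'$ is uniform modulo $B^M$. Define three partitions, each coarser than the previous one:
\begin{gather*}
\cD_{i,j}=(Y_j,\lfloor\zeta\rfloor)\,,\qquad\cD^-_{i,j}=\big(Y_j,(\lfloor\zeta_k/B^k\rfloor)_{k=0}^d\big)\,,\\
\cC_{i,j}=\big(Y_j,\lfloor\zeta_0\rfloor,\lfloor\zeta'/B^M\rfloor\big)\,.
\end{gather*}
Let $t=[\zeta_0-\lfloor\zeta_0\rfloor]_{dK}$ and $y=[B^j(Y-Y_j)]_K$.

The partition $\cC_{i+K,j}$ determines $t$, and determines $\zeta'$ up to $O(B^{-a})$. Next, $\zeta^{i,j+K}=\Delta_{B^{-K}}U_y\zeta$ and
\[
U_y(0,\zeta'-\zeta_0\gamma_\circ(y))=U_y\zeta-(\zeta_0,0)\,.
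\]
So $\cC_{i,j+K}$ determines $y$ and $\lfloor\zeta_0\rfloor$, and determines $\zeta'-t\gamma_\circ(y)$ up to $O(B^{-a})$. Put
\[
u_{i,j}=I(y;\cC_{i+K,j}|\cC_{i,j})\,,\qquad v_{i,j}=I(t;\cC_{i,j+K}|\cC_{i,j})\,.
\]
The partitions $\cC_{i,j}$ increase with $i$, so $u_{i,j}=H(Y_{j+K}|\cC_{i,j})-H(Y_{j+K}|\cC_{i+K,j})$. Both terms lie in $[0,K]$, and telescoping gives
\begin{equation}\label{eq:rows}
\sum_{i=0}^Lu_{i,j}\le K^2\,.
\end{equation}

In $j$, the partitions are almost increasing. Indeed, $\cC_{i,j+K}$ confines $\zeta'$ to a cube of side $O(1)$. This cube meets $O(1)$ cells of the $B^M$-grid, and it meets more than one with probability $O(B^{-M})$. Thus $H(\cC_{i,j}|\cC_{i,j+K})\lesssim B^{-M}$. With $T=[G_0]_{d(i+K)}$, it follows that
\[
v_{i,j}\le H(T|\cC_{i,j})-H(T|\cC_{i,j+K})+O(B^{-M})\,.
\]
Both entropies lie in $[0,dK]$, so
\begin{equation}\label{eq:cols}
\sum_{j=0}^Lv_{i,j}\le dK^2+O(LB^{-M})\,.
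\end{equation}

\emph{Step 3: saturation.} Suppose that $i\notin\cK$, $j+1\notin\cN$ and $i+j<L$. The partition $\cC_{i,j}$ is a function of $(G,Y_j,V)$. Moreover, $(\cH_i,V)$ determines $\zeta^{i,j}$ up to $O(1)$ whenever $i+j\le L$, because then $di+kj\le kL+(d-k)i$. So \eqref{eq:spread} gives
\[
\fg([y]_1|\cC_{i,j})+\fg([t]_d|\cC_{i,j})\lesssim\eps\,.
\]
By Markov's inequality, Lemma~\ref{lem:comm} applies to the law of $(t,y,\zeta')$ given $(\cC_{i,j},V)$, except with probability $O(\eps)+B^{2a+1}(u_{i,j}+v_{i,j})$. Therefore
\begin{equation}\label{eq:sat}
H(\cD_{i,j})-H(\cD^-_{i,j})\ge D-\kappa-O(\eps)-DB^{2a+1}(u_{i,j}+v_{i,j})\,.
\end{equation}
For all other $(i,j)$, the left side is non-negative.

\emph{Step 4: summing over scales.} By \eqref{eq:rows}, among the first $\lceil\eps L\rceil$ indices outside $\cK$ there is an $i$ with $\sum_{j\le L}u_{i,j}\le2K^2/\eps$. Fix it, and let $J=L-i$.

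Given $\cD^-_{i,j+1}$, we know $Y_{j+1}$, and we know $\zeta^{i,j}$ up to $O(1)$. Also, $\cD_{i,j}$ is a function of $(G,Y_j,V)$. Hence
\[
H(\cD^-_{i,j+1})\ge H(\cD_{i,j})+H(Y_{j+1}|G,Y_j)-\kappa\,.
\]
Sum this over $0\le j<J$ and use \eqref{eq:sat} and \eqref{eq:cols}. If $B$ is large in terms of $\eps$, and $L$ is large in terms of $B$ and $\eps$, we get
\[
H(\cD_{i,J})\ge H(\cD_{i,0})+H(Y_J|G)+D(J-|\cN|)-C_d\eps L\,.
\]
Since $\cD_{i,0}$ confines $G$ to a cube of side $B^{-di}$, sparseness gives $H(\cD_{i,0})\ge H(G)-d^2J-\kappa$. Finally, $(\cH_i,V)$ determines $(\cD_{i,J},Y)$ up to $O(1)$ choices, so
\[
H(\cH_i)\ge H(\cD_{i,J})+H(Y|G,Y_J)-\kappa\,.
\]
Adding these and using $H(G,Y)=\log|\cI'|$ gives \eqref{eq:lowerH}.
\end{proof}

\section{A vector-valued maximal inequality}\label{sec:vec}

Theorem~\ref{thm:inc} loses the exponent $D$ at each thin level. For the sharp result we must reduce this to $d$, and also pass to a general curve. We do both by applying the theorem on one block of scales at a time.

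For $a\colon\Q_n\to[0,\infty)$, let $\mathcal V(a)$ be the best constant in
\[
\Big\|\sup_{1\le t\le2}\sum_{I\in\Q_n}a(I)F_I(x+t\gamma(y_I))\Big\|_{L^p(dx)}\le\mathcal V(a)\Big(\sum_I\|F_I^*\|_p^p\Big)^{1/p}\,.
\]
Here $F_I\ge0$ and $F_I^*(z)=\sup\{F_I(z+A_Ih):|h|_\infty\le1\}$.

\begin{proposition}\label{prop:vec}
For each $\eps>0$, there are arbitrarily large $w$, and multiples $w^*$ of $w$, such that for all multiples $n$ of $w^*$,
\[
\mathcal V(a)\lesssim_{\eps,w^*} b^{\eps n}(\max a)^{1/p}\max_\cN\,a_\cN^{1/p'}b^{d|\cN|/p}\,.
\]
The maximum is over unions $\cN$ of $w$-blocks.
\end{proposition}

\begin{corollary}\label{cor:vec}
There are $\beta\in(0,1)$ and $w^*$ such that the weights of Lemma~\ref{lem:mixed} satisfy $\|\mathcal V(a)\|_q\lesssim b^{-\beta n}\|H\|_q$ for all multiples $n$ of $w^*$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:mixed} and H\"older's inequality, the term of a given $\cN$ has $L^q$ norm at most
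\[
b^{\eps n}C_0^{n/w}b^{-(\alpha n+(\alpha(p-1)-d)|\cN|)/p}\|H\|_q\,.
\]
We have $\alpha n+(\alpha(p-1)-d)|\cN|\ge n\min\{\alpha,\alpha p-d\}$, and this minimum is positive. There are $2^{n/w}$ sets $\cN$. Take $\eps$ small and $w$ large.
\end{proof}

For $g=(x,t)\in\R^{d+1}$, put $\Lambda_Ig=(-t,A_I^{-1}(x+t\gamma(y_I)))$. A \emph{cell} of level $j$ and side $\varrho\le1$ is a set
\[
\{(g,I):\Lambda_Ig\in\mathbf q\}\,,
\]
where $I\in\Q_j$ is fixed and $\mathbf q$ is a $b$-adic cube of side $\varrho$. Its \emph{weight} is $|I|^D\varrho^d$. A \emph{pack} $E$ is a finite union of cells of the same level and side, and $\wt(E)$ is their total weight. A set of $B$-adic intervals of length $B^{-L}$ is \emph{uniform with branching numbers} $m_1,\dots,m_L$ if each of its ancestors of generation $l-1$ has exactly $m_l$ children that meet it.

\begin{lemma}\label{lem:block}
Let $E$ be a pack of level $j+\ell$, and let $\delta=b^{-\ell}$. For $I\in\Q_j$, let $E(g,I)$ be the set of $I'\subset I$ with $(g,I')\in E$. The implicit constants below depend only on $\gamma$.
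\begin{enumerate}
\item For $s>0$, the set $\{(g,I):|E(g,I)|\ge s\}$ is covered by a pack of weight $\lesssim\delta^{-d}s^{-1}\wt(E)$.
\item Let $0<\eps<1$. Suppose that $\delta=B^{-L}$, where $B$ is a power of $b$ and Theorem~\ref{thm:inc} holds for $B,L$ and $\eps^2$. Suppose that $b^{-j}\le\delta^d$. Fix $m_1,\dots,m_L$, and put
\[
m=\prod m_l\,,\qquad e=\#\{l:m_l<B^\eps\}\,,\qquad P=1+D/\eps\,.
\]
For $0<\lambda\le1$, call $(g,I)$ \emph{rich} if $E(g,I)$ contains at least $\lambda m$ elements of some uniform set with these branching numbers, after rescaling $I$ to $[0,1)$. Then the rich pairs are covered by $L+1$ packs of total weight
\[
\lesssim\delta^{-(D+1)\eps}B^{De}\lambda^{-P}m^{-1}\wt(E)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho$ be the side of $E$. Let $I'\subset I$ have relative position $y\in\delta\Z\cap[0,1)$. By \eqref{eq:frames},
\begin{equation}\label{eq:model}
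\Lambda_{I'}\Lambda_I^{-1}=\Delta_\delta\big(U_y+O(|I|)\big)\,,
\end{equation}
where the matrix in parentheses and its inverse are bounded. For $\gamma_I=\gamma_\circ$ the error vanishes, as one checks from $U_y(1,\gamma_\circ(y+u))=(1,\gamma_\circ(u))$. Thus, in the coordinates $\Lambda_I$, a cell of $E$ is a bounded linear image of a box with sides $\varrho,\varrho\delta,\dots,\varrho\delta^d$.

(1) Each cell of $E$ meets $O(\delta^{-D})$ cells of level $j$ and side $\varrho\delta^d$. Each of these has $\delta^{d^2-D}$ times its weight. The cells needed for the cover are each met by at least $s$ cells of $E$. Since $d^2-2D=-d$, double counting gives the claim.

(2) Fix a cell $\mathbf c$ of level $j$ and side $\varrho$, and rescale its cube to $[0,1)^{d+1}$. Let $n(\mathbf c)$ be the number of cells of $E$ that meet it. Each cell of $E$ meets $O(1)$ such $\mathbf c$.

Let $\mathcal R$ be the set of corners of those $\delta^d$-cubes that contain a rich parameter. Let $\cL\subset\mathcal R$ be a maximal sparse subset. Every point of $\mathcal R$ lies in a cube for which the sparseness bound is attained. The maximal such cubes are disjoint. So the rich parameters are covered by cubes with sides $\varrho'\in\{B^{-di}:0\le i\le L\}$ and
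\begin{equation}\label{eq:cover}
\sum(\varrho')^d\le\delta^{d^2}|\cL|\,.
\end{equation}

For each point of $\cL$, choose a rich parameter in its cube and $\lceil\lambda m\rceil$ intervals $I'$ witnessing this. We obtain a set $\cI$ of $\lceil\lambda m\rceil|\cL|$ pairs. Since $|I|\le\delta^d$, \eqref{eq:model} shows that the corresponding cell of $E$ determines $\pi(g,y)$ up to $O(1)$ choices. Hence $|\pi(\cI)|\lesssim n(\mathbf c)$.

Apply Theorem~\ref{thm:inc}. Some fibre of $\cI'$ is an $\cN$-thin subset of a uniform set, with at least $\delta^{\eps^2}\lambda m$ elements. Such a subset has at most $m/\prod_{l\in\cN}m_l$ elements. So $B^{\eps(|\cN|-e)}\le\delta^{-\eps^2}\lambda^{-1}$, and the theorem gives
\[
\lambda m\,\delta^{d^2}|\cL|\lesssim\delta^{-\eps^2}\,B^{De}\delta^{-D\eps}\lambda^{-D/\eps}\,\delta^Dn(\mathbf c)\,.
\]
Multiply \eqref{eq:cover} by $|I|^D\varrho^d$, sum over $\mathbf c$, and group the resulting cells by their side.
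\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vec}]
We prove the bound with $b^{C\eps n}$, where $C$ is independent of $\eps$. Let $N=\lceil\eps^{-3}\rceil$. Choose a large $w=w_1$, and then $w_2,\dots,w_{N+1}=w^*$, each a multiple of the previous one, so that Theorem~\ref{thm:inc} holds with $\eps^2$, $B=b^{w_i}$ and $L=w_{i+1}/w_i$ for all $i\le N$.

For each $I\in\Q_n$, tile $\R^d$ by the boxes $A_I(k+[0,1)^d)$, $k\in\Z^d$. Let $E$ be a finite set of pairs consisting of an interval and one of its boxes, and let $|E|$ be the sum of the volumes. Let $S(x,t)$ be the set of $I$ such that $x+t\gamma(y_I)$ lies in a box paired with $I$.

\emph{Step 1: choosing the block length.} Fix branching numbers $\bm$ in base $b^w$, and let $|\bm|$ be their product. Let $X_\bm$ be the set of $x$ such that $S(x,t)$ contains a uniform set with these numbers for some $t\in[1,2]$.

For a level $l\le n$, let $s_i(l)\in[0,1]$ be $w_i^{-1}\log_b$ of the total branching in the $w_i$-block containing $l$. Then $s_{i+1}$ is the average of $s_i$ over $w_{i+1}$-blocks. By orthogonality, some $i\le N$ satisfies $\sum_l(s_i(l)-s_{i+1}(l))^2\le\eps^3n$. Put
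\[
\cN=\cN(\bm)=\{l:s_{i+1}(l)\le2\eps\}\,.
\]
At most $\eps n$ levels outside $\cN$ have $s_i(l)<\eps$. Every uniform set with the numbers $\bm$ has an $\cN$-thin subset with at least $b^{-2\eps n}|\bm|$ elements. We claim that
\begin{equation}\label{eq:Xm}
|X_\bm|\lesssim b^{C\eps n}b^{d|\cN|}|\bm|^{-1}|E|\,.
\end{equation}

\emph{Step 2: proof of \eqref{eq:Xm}.} Let $\ell=w_{i+1}$, $B=b^{w_i}$ and $P=1+D/\eps$. For a non-negative function $F$ on $\R^{d+1}\times\Q_j$, put
\[
[F]=\inf\Big\{\sum_kc_k\wt(E_k)^{1/P}\,:\,F\le\sum_kc_k\mathbf 1_{E_k},\ c_k\ge0,\ E_k\text{ packs}\Big\}\,.
\]
For the $\ell$-block that follows level $j$, let $m$ be its total branching and define
\[
T_jF(g,I)=\max_{\mathcal S}\ \frac1m\sum_{I'\in\mathcal S}F(g,I')\,.
\]
The maximum is over uniform sets $\mathcal S$ of descendants of $I$ in $\Q_{j+\ell}$, with the branching numbers in base $B$ that $\bm$ prescribes. The operator $T_j$ is monotone and sublinear.

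For a pack $E'$, the nonzero values of $T_j\mathbf 1_{E'}$ lie in $[1/m,1]$. So $T_j\mathbf 1_{E'}$ is at most the sum of $2\lambda\mathbf 1\{T_j\mathbf 1_{E'}\ge\lambda\}$ over $O(\ell)$ dyadic values $\lambda$. Lemma~\ref{lem:block} then gives
\[
[T_jF]^P\le(C\ell^2)^P\,\Theta_jm^{-1}[F]^P\,.
\]
For the blocks in $\cN$, and for the first $d$ blocks, we use part (1), with $\Theta_j=b^{d\ell}$. For the others we use part (2), with $\Theta_j=b^{(D+1)\eps\ell}B^{De}$. If $w$ is large, then $(C\ell^2)^P\le b^{\eps\ell}$. By Step 1, $\prod\Theta_j\lesssim b^{C\eps n}b^{d|\cN|}$.

The set $\{((x,t),I):1\le t\le2,\ I\in S(x,t)\}$ lies in a pack of level $n$, side $1$ and weight $\lesssim|E|$. Applying all the $T_j$ to its indicator gives a function $F_0$ at level $0$, with $\sup_tF_0(x,t)\ge1$ on $X_\bm$. The projection of a level $0$ cell to the $x$-space has measure at most a constant times its weight. So $|X_\bm|\lesssim[F_0]^P$, which proves \eqref{eq:Xm}.

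\emph{Step 3: conclusion.} By pigeonholing from the finest generation upwards, every nonempty $S\subset\Q_n$ contains a uniform set in base $b^w$ with at least $(Cw)^{-n/w}|S|$ elements, whose branching numbers are powers of $2$; compare \cite{KS}. There are at most $(Cw)^{n/w}$ such sequences $\bm$, and $(Cw)^{n/w}\le b^{\eps n}$ if $w$ is large.

Suppose that all intervals occurring in $E$ have $a_0/2<a(I)\le a_0$. If $X_\bm\ne\varnothing$, then $a_0|\bm|\le2b^{2\eps n}a_{\cN(\bm)}$ by Step 1. Hence \eqref{eq:Xm} gives
\[
\Big\|\sup_ta_0|S(x,t)|\Big\|_p^p\le b^{p\eps n}\sum_\bm(a_0|\bm|)^p|X_\bm|\lesssim b^{C\eps n}a_0\max_\cN\big(a_\cN^{p-1}b^{d|\cN|}\big)|E|\,.
\]

Now take general $F_I$, vanishing unless $a_0/2<a(I)\le a_0$. Replace $F_I$ on each box by its supremum there, which is at most $F_I^*$ on that box. Let $E_k$ consist of the pairs on which $F_I\in(2^{k-1},2^k]$, with associated sets $S_k$. For fixed $(x,t)$, the terms smaller than $b^{-n}$ times the largest one add up to at most the largest one. The other terms fall into $O(n)$ classes $k$. Hence
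\[
\Big(\sum_IF_I(x+t\gamma(y_I))\Big)^p\lesssim n^{p-1}\sum_k2^{kp}|S_k(x,t)|^p\,.
\]
Apply the previous bound to each $E_k$. Finally, sum over $a_0=2^{-l}\max a$, $l\ge0$, using the triangle inequality; the factor $a_0^{1/p}$ makes the sum converge.
\end{proof}

\section{The upper bound of the critical exponent}\label{sec:upper}

In this section $B$ is a large power of $b^{w^*}$, with $w^*$ from Corollary~\ref{cor:vec}. The letter $\theta$ denotes a power of $1/B$ not exceeding a small $\theta_0(B)$, which is itself such a power. Let $\cJ_\theta$ be the $b$-adic intervals of length $\theta$. Implicit constants may now depend on $B$.

For $J\in\cJ_\theta$, write $\eta=\eta_J=A_J^T\xi$ and $\eta'=(\eta_2,\dots,\eta_d)$. Fix a small $c_1>0$, depending only on $d$, such that
\begin{equation}\label{eq:nonstat}
|\eta'|\le2c_1|\eta_1|\quad\Longrightarrow\quad|\eta\cdot\gamma_J'(s)|\ge|\eta_1|/2\ \text{ for }0\le s\le1\,.
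\end{equation}
Let $\Sigma_R=\{|\eta|\le2R\}$ for $R\in\{1,2,4\}$. For dyadic $R\ge8$, let
\[
\Sigma_R=\{R/2\le|\eta|\le2R,\ |\eta'|\le c_1|\eta_1|\}\,.
\]
The \emph{scale} of the pair $(\theta,R)$ is $r=\theta/R$. For a measure $\rho$ on $[0,1]$ and $f=(f_J)_{J\in\cJ_\theta}$, put
\[
T_\rho f(x)=\sup_{1\le t\le2}\Big|\sum_J\int_Jf_J(x+t\gamma(y))\,d\rho(y)\Big|\,,\qquad\|f\|=\Big(\sum_J\|f_J\|_p^p\Big)^{1/p}\,.
\]
Let $O_\rho(\theta,R)$ be the best constant in $\|T_\rho f\|_p\le O_\rho(\theta,R)\|f\|$ when each $\widehat{f_J}$ is supported in $\{\xi:\eta_J\in\Sigma_R\}$.

We first split the frequencies according to their distance from a stationary point of the phase. Decompositions of this kind are standard for curve averages; see \cite{KLO,BGHS}.

\begin{lemma}\label{lem:decomp}
There are $C_1$, independent of $B$, and $c_0=c_0(B)>0$ with the following property. Let $f=(f_{J^*})_{J^*\in\cJ_{\theta^*}}$ have compact Fourier supports. Then, for every finite measure $\rho$,
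\[
\|T_\rho f\|_p\lesssim\|f\|\sum_{\theta\le\theta^*}\sum_R\theta^{-C_1/\ln B}\,O_\rho(\theta,R)\,.
\]
\begin{enumerate}
\item If $\theta^*\ge b^{-n}$ and $|\eta_{J^*}|\le c_0\theta^*b^n$ on the Fourier supports, only pairs of scale $r\ge b^{-n}$ are needed.
\item If $|\xi|\sim2^l$ on the Fourier supports, only pairs of scale $r\lesssim2^{-l/d}$ are needed.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\le\chi\le1$ be smooth away from $0$ and homogeneous of degree $0$, equal to $1$ where $|\eta'|\ge c_1|\eta_1|$ and to $0$ where $|\eta'|\le c_1|\eta_1|/2$. Let $0\le\phi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\Omega_J(\xi)=\chi(\eta_J)\big(1-\phi(|\eta_J|)\big)\,.
\]
Let $J'\in\cJ_{\theta/B}$ be a child of $J$, at relative position $s$. By \eqref{eq:frames},
\[
(\eta_{J'})_k=B^{-k}\eta_J\cdot\gamma_J^{(k)}(s)/k!\,.
\]
If $B$ is large, then $|\eta_{J'}|\le|\eta_J|/2$, and \eqref{eq:nonstat} shows that $\chi(\eta_J)<1$ implies $\chi(\eta_{J'})=0$. So $\Omega_J=1$ wherever $\Omega_{J'}\ne0$.

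Next, for fixed $\xi\neq0$, at most $C$ children of $J$ have $\Omega_{J'}(\xi)\ne0$, with $C$ independent of $B$. To see this, consider the polynomial $Q(s)=\eta_J\cdot\gamma_\circ'(s)$. If $s$ is at distance at least $C'/B$ from its complex roots, then $|Q^{(k)}(s)|\le(dB/C')^k|Q(s)|$ for all $k$. This also gives $|Q(s)|\gtrsim_d B^{1-d}|\eta_J|$. Since $\gamma_J=\gamma_\circ+O(\theta)$, we conclude that $\chi(\eta_{J'})=0$, provided $C'$ is a large constant and $\theta_0(B)$ is small.

Write $\hat J$ for the parent of $J\subsetneq J^*$, and put $\Omega_{\hat J}=1$ for $J=J^*$. For each $y\in J^*$, telescoping gives $1=\sum_{y\in J\subset J^*}(\Omega_{\hat J}-\Omega_J)$. Split each term smoothly into pieces $m_{J,R}$, supported where $|\eta_J|\le2$ for $R=1$ and where $R/2\le|\eta_J|\le2R$ for $R\ge2$. Then $m_{J,R}$ is supported in $\{\eta_J\in\Sigma_R\}$. It is a smooth bump in the variable $\eta_J/R$, with uniform bounds, so its kernel is bounded in $L^1$.

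For fixed $\theta$ and $R$, the supports of the $m_{J,R}$, $J\subset J^*$, overlap $O(\theta^{-C_1/\ln B})$ times. Let $f_{J,R}$ be the result of applying this multiplier to $f_{J^*}$. Interpolation between $L^2$ and $L^\infty$ gives
\[
\sum_{J\subset J^*}\|f_{J,R}\|_p^p\lesssim\theta^{-C_1/\ln B}\|f_{J^*}\|_p^p\,,
\]
and the stated inequality follows.

On the support of $m_{J,R}$ we have $|\eta_J|\gtrsim R$, unless $J=J^*$ and $R=1$. Since $|\eta_J|\lesssim(\theta/\theta^*)|\eta_{J^*}|$, we get (1) for small $c_0$. For (2), note that $R\gtrsim|\eta_J|\gtrsim\theta^d2^l$, so $r\lesssim\min\{\theta,\theta^{1-d}2^{-l}\}\le2^{-l/d}$.
\end{proof}

Let $\fB_n$ be the supremum, over $\theta\ge b^{-n}$ and admissible $\rho$ of depth $n$, of the expected norm of $T_\rho$ on families $(f_J)_{J\in\cJ_\theta}$ whose Fourier supports satisfy $|\eta_J|\le c_0\theta b^n$. Put $\fB_n=0$ if there is no such $\theta$.

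\begin{proposition}\label{prop:piece}
There is $c>0$, independent of $B$, such that the following holds. If $\rho$ is admissible of depth $n\le\infty$ and $r=\theta/R\ge b^{-n}$, then
\[
\E\,O_\rho(\theta,R)\lesssim r^c(1+\fB_m)
\]
for some $m=m(r)<\log_b(1/r)$.
\end{proposition}

\begin{proof}
Let $\eps_0>0$ be small in terms of $\beta$ and $d$. Let $m$ be the largest multiple of $w^*$ with $\sigma:=b^{-m}\ge r^{1-\eps_0}$, and put $K=\sigma/r\sim r^{-\eps_0}$.

When working with $f_J$, we use the coordinates $A_J^{-1}z$, in which its frequencies satisfy $|\eta|\le2R$. In these coordinates, let $v_R(z)=R^d(1+R|z|)^{-2d}$ and $F=|f_J|*v_R$. Then $|f_J|+R^{-1}|\nabla f_J|\lesssim F$, and $F$ changes by a bounded factor under translations of size $O(1/R)$.

\emph{Small $R$.} Suppose that $R<K^3$ or $K<B$; in the second case $R\le1/r\lesssim1$. We have $F\le R^d|f_J|*v_1$, and $|f_J|*v_1$ changes by a bounded factor along the whole arc $x+t\gamma(J)$. So Corollary~\ref{cor:vec}, for the weights $\rho(J)$, gives
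\[
\E\,O_\rho(\theta,R)\lesssim R^d\theta^\beta\lesssim K^{3d+3}r^\beta\lesssim r^{\beta/2}\,.
\]
From now on $R\ge K^3$ and $K\ge B$.

\emph{Step 1: oscillation along short arcs.} Let $I\in\Q_m$ lie in $J$, at relative position $s_I$. Its relative length is $\sigma/\theta=K/R$. The arc $x+t\gamma(I)$ is parametrized by
\[
z(u)=z(0)+t\big(\gamma_J(s_I+uK/R)-\gamma_J(s_I)\big)\,,\qquad0\le u\le1\,.
\]
Put $\varphi(u)=f_J(z(u))$. The contribution of $I$ to $T_\rho f(x)$ is $\nu_m(I)\int\varphi\,d\rho_I$. We claim that
\begin{equation}\label{eq:osc}
\|\varphi\|_*\lesssim\Big(\int_0^1F(z(u))^p\,du\Big)^{1/p}\,.
\end{equation}
For the levels with $b^l\ge K$, this follows from Jensen's inequality. For the others, define $f^s$ by $\widehat{f^s}=\widehat{f_J}/(2\pi i\,\eta\cdot\gamma_J'(s))$. By \eqref{eq:nonstat}, $|f^s|+|\partial_sf^s|\lesssim F/R$. With $s=s_I+uK/R$,
\[
\frac{d}{du}f^s(z(u))=\frac KR\big(t\varphi(u)+(\partial_sf^s)(z(u))\big)\,.
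\]
So for $Q=[u_1,u_2)\in\Q_l$,
\[
\Big|\int_Q\varphi\Big|\lesssim\frac{F(z(u_1))+F(z(u_2))}K+\frac1R\int_QF(z(u))\,du\,.
\]
Since $|Q|\ge1/K$, we have $F(z(u_i))^p\lesssim K\int_QF(z(u))^p\,du$. Summing over $Q$ shows that $\|E_l\varphi\|_p$ is at most $C(b^l/K)^{1/p'}$ times the right side of \eqref{eq:osc}, as claimed.

\emph{Step 2: few bad intervals.} Tile $\R^d$ by cubes $\omega$ of side $K/R$, in the coordinates of $J$. We call them windows. The arc lies in a fixed dilate $C\omega$ of the window containing $z(0)$. Put
\[
\tilde F=|f_J|*v_{R/K}\,,\qquad N_\omega=CK^d\inf_\omega\tilde F\,.
\]
After rescaling $\omega$ to the unit cube, $f_J/N_\omega$ becomes a $K$-Lipschitz function on a fixed cube, bounded by $1$. Choose a $K^{-d-1}$-net $\mathcal G$ in this class of functions, in the uniform norm, with $\ln|\mathcal G|\lesssim K^{C_d}$. Choose also a grid of mesh $K^{-d-2}$ for the rescaled starting point $z(0)\in[0,1]^d$ and for $t\in[1,2]$.

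For $h\in\mathcal G$, $I\in\Q_m$ and a grid point, let $\tilde\varphi$ be the restriction of $h$ to the corresponding rescaled arc. Let $Z_I^*$ be given by Lemma~\ref{lem:test} for $\rho_I$, with $\lambda^2=C\log(1/r)$. Call $I$ \emph{bad for $h$} if $|\int\tilde\varphi\,d\rho_I|>Z_I^*\|\tilde\varphi\|_*$ for some grid point.

If $C$ is large, this event has probability at most $b^{-m}$. For fixed $h$, these events are independent. Let $\Xi$ be the maximum over $h\in\mathcal G$ of the number of intervals that are bad for $h$. Then $\E e^\Xi\le e^2|\mathcal G|$, so
\begin{equation}\label{eq:Xi}
\|\Xi\|_{q'}\lesssim K^{C_d}\,.
\end{equation}

Assign to each $(J,\omega)$ an element of $\mathcal G$ approximating the rescaled $f_J/N_\omega$, and call $I\subset J$ bad for $\omega$ if it is bad for that element. Let $H_I$ be the total mass of $\rho_I$. We always have $|\int\varphi\,d\rho_I|\le N_\omega H_I$. If $I$ is not bad for $\omega$, choose a grid point with $\|\varphi/N_\omega-\tilde\varphi\|_\infty\lesssim K^{-d-1}$. This gives
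\begin{equation}\label{eq:good}
\Big|\int\varphi\,d\rho_I\Big|\lesssim Z_I'\big(\|\varphi\|_*+\tilde F(z(0))\big)\,,\qquad Z_I'=Z_I^*+K^{-1}H_I\,.
\end{equation}
The $Z_I'$ are i.i.d.\ and independent of $\nu_m$, with $\|Z_I'\|_q\lesssim(\log(1/r))^4K^{-\alpha/2}$.

\emph{Step 3: the bad intervals.} Let $F_I=N_\omega$ on the windows for which $I$ is bad, and $F_I=0$ elsewhere. By \eqref{eq:frames}, $A_I[-1,1]^d$ has diameter $O(K/R)$ in the coordinates of $J$. At most $\Xi$ intervals are bad for each window. Hence
\[
\sum_I\|F_I^*\|_p^p\lesssim\Xi K^{dp}\|f\|^p\,.
\]
So the bad intervals contribute at most $C\,\Xi K^d\,\mathcal V(a)$ to the norm, where $a(I)=\nu_m(I)H_I$. By H\"older's inequality, \eqref{eq:Xi} and Corollary~\ref{cor:vec}, this has expectation $\lesssim K^{C_d+d}\sigma^\beta\lesssim r^{\beta/2}$.

\emph{Step 4: the other intervals.} Let $\theta'$ be the power of $1/B$ in $(\theta/(BK),\theta/K]$. Then $\theta'\ge\sigma$, since $R\ge BK^2$. For $J'\in\cJ_{\theta'}$ at relative position $s'$ in $J$, put
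\[
G_{J'}(z)=\Big(\int_\R F\big(z+uKR^{-1}\gamma_J'(s')\big)^p\frac{du}{1+u^2}\Big)^{1/p}+\tilde F(z)\,.
\]
Then $\|G_{J'}\|_p\lesssim\|f_J\|_p$. If $I\subset J'$, then $z(u)=z(0)+tuKR^{-1}\gamma_J'(s')+O(1/R)$. By \eqref{eq:osc}, the right side of \eqref{eq:good} is therefore $\lesssim Z_I'G_{J'}(z(0))$.

Consider the box $\Pi=(\sigma/\theta')A_{J'}[-1,1]^d$. By \eqref{eq:frames}, in the coordinates of $J$ its first generator is $KR^{-1}\gamma_J'(s')$, and the others have length $O(1/R)$. So $G_{J'}$ changes by a bounded factor under translations in $\Pi$. The arc $x+t\gamma(I)$ lies in a translate of a bounded dilate of $\Pi$.

Convolve $G_{J'}$ with a non-negative, $L^1$-normalized Schwartz kernel adapted to $\Pi$, chosen with Fourier support in $\{|\eta_{J'}|\le c_0\theta'b^m\}$. The result $\tilde G_{J'}$ satisfies $\|\tilde G_{J'}\|_p\lesssim\|f_J\|_p$ and
\[
G_{J'}(z(0))\lesssim\tilde G_{J'}(x+t\gamma(y))\quad\text{for all }y\in I\,.
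\]
Adding a constant to $Z_I'/\|Z_I'\|_q$ gives a variable $Z$ with $\E Z=1$ and $\|Z\|_q\le2$. So the intervals that are not bad contribute at most $C\|Z_I'\|_q\,T_{\nu_m^Z}\tilde G(x)$. Each $J$ contains $O(K)$ intervals $J'$, so $\|\tilde G\|\lesssim K^{1/p}\|f\|$. Altogether,
\[
\E\,O_\rho(\theta,R)\lesssim r^{\beta/2}+(\log(1/r))^4K^{1/p-\alpha/2}\,\fB_m\,.
\]
Since $1/p<\alpha/2$ and $K\sim r^{-\eps_0}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of boundedness in Theorem~\ref{thm:main}]
Fix $B$ so large that $C_1/\ln B\le c/2$. There are $O(i)$ pairs $(\theta,R)$ of scale $r\sim2^{-i}$, and $\theta\ge r$. Lemma~\ref{lem:decomp}(1) and Proposition~\ref{prop:piece} give
\[
\fB_n\lesssim\sum_{(\theta,R):\,r\ge b^{-n}}r^{c/2}(1+\fB_{m(r)})\,,\qquad m(r)<n\,.
\]
By induction, each $\fB_n$ is finite. Separating finitely many pairs from the convergent sum, we get $\fB_n\le C+\frac12\max_{m<n}\fB_m$. Hence $\sup_n\fB_n<\infty$.

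Let $A_l$ be the best constant in
\[
\Big\|\sup_{1\le t\le2}\Big|\int f(x+ty)\,d\mu(y)\Big|\Big\|_p\le A_l\|f\|_p
\]
for $f$ with frequencies in $2^{l-1}\le|\xi|\le2^{l+1}$. Apply Lemma~\ref{lem:decomp}(2) with $\theta^*=\theta_0$ and $f_{J^*}=f$, and Proposition~\ref{prop:piece} with $\rho=\nu$. We get $\E A_l\lesssim2^{-cl/(4d)}$, so $\sum_{l\ge1}A_l<\infty$ almost surely.

The passage to all dilations is as in \cite{Bourgain}. Let $0\le f\in C_c^\infty$, with Littlewood--Paley pieces $P_jf$. For $2^k\le t\le2^{k+1}$, write $f=P_{\le-k}f+\sum_{l\ge1}P_{l-k}f$. The first term contributes at most $C\mu(\R^d)$ times the Hardy--Littlewood maximal function. For fixed $l$, bound the supremum over $k$ by the $\ell^p$ sum. By scaling, and since $p\ge2$, the resulting norm is at most
\[
A_l\Big(\sum_k\|P_{l-k}f\|_p^p\Big)^{1/p}\lesssim A_l\|f\|_p\,.
\]
So $\|M_\mu f\|_p\le C\|f\|_p$, with a finite random $C$. This extends to lower semicontinuous functions by monotone convergence, and to Borel functions by taking lower semicontinuous majorants. Finally, take a sequence of exponents decreasing to $d/\alpha_{\min}$ and interpolate with $L^\infty$.
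\end{proof}

\section{The lower bound of the critical exponent}\label{sec:lower}

The lower bound is a Knapp example, valid for every measure on the curve. Dilations can move its heaviest arc onto a fixed box.

\begin{lemma}\label{lem:knapp}
There is a finite set $Y_0\subset[0,1]$ with the following property. Let $\rho$ be a finite measure on $[0,1]$, and suppose that $M_{\rho\circ\gamma^{-1}}$ is bounded on $L^p$. Then $\dim(\rho,y)\ge d/p$ for all $y\in\spt\rho\setminus Y_0$.
\end{lemma}

\begin{proof}
Let $\mathbf n(y)$ be a smooth unit vector orthogonal to $\gamma'(y),\dots,\gamma^{(d-1)}(y)$. Let $Y_0$ be the zero set of $P=\mathbf n\cdot\gamma$. Differentiation shows that, for $l\ge1$, the product $\mathbf n^{(k)}\cdot\gamma^{(l)}$ vanishes when $k+l<d$ and is nonzero when $k+l=d$. So $\mathbf n,\dots,\mathbf n^{(d-1)}$ is a basis, and
\[
P^{(k)}=\mathbf n^{(k)}\cdot\gamma\quad(k<d)\,,\qquad P^{(d)}=\mathbf n^{(d)}\cdot\gamma+\mathbf n^{(d-1)}\cdot\gamma'\,.
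\]
These cannot all vanish at the same point. Hence $Y_0$ is finite.

Let $y\notin Y_0$. Let $f$ be the indicator of the box $\sum_{k\le d}[-C\sigma^k,C\sigma^k]\gamma^{(k)}(y)$, whose volume is $\sim\sigma^D$. By Taylor's formula, the maximal function of $f$ is at least $\rho([y-\sigma,y+\sigma])$ on the set
\[
-[1,2]\gamma(y)+\sum_{k<d}[-\sigma^k,\sigma^k]\gamma^{(k)}(y)\,.
\]
This set has volume $\sim_y\sigma^{D-d}$, because $P(y)\ne0$. So $\rho([y-\sigma,y+\sigma])^p\lesssim\sigma^d$.
\end{proof}

\begin{proof}[Proof of unboundedness in Theorem~\ref{thm:main}]
By (F2), $\nu$ has no atoms. So on non-extinction, some $b$-adic interval $I$ has $\nu(I)>0$ and closure disjoint from $Y_0$. Almost surely, (F2) holds for all the countably many sub-cascades. Thus the closure of $I$ contains points with $\dim(\nu,y)<\alpha_{\min}+\eps$, for every $\eps>0$. By Lemma~\ref{lem:knapp}, boundedness on $L^p$ forces $p\ge d/\alpha_{\min}$.
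\end{proof}

\end{document}
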